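\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fs}{{\mathfrak s}}
\newcommand{\fsl}{{\mathfrak{sl}}}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\La}{\Lambda^{\vee}_g}
\newcommand{\ii}{\sqrt{-1}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
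\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]

\begin{document}

\title{Hodge Integrals, Hook Lengths, and Affine Dynkin Diagrams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Mari\~no--Vafa formula to the basic representations of all simply laced affine Lie algebras.
Type $A$ gives the original formula.
Types $D$ and $E$ evaluate, in all genera and with any number of marked points,
integrals of five Hodge classes no two of which cancel.
In type $D$ we obtain a formula with a free parameter in terms of projective characters of the symmetric groups,
together with its cut-and-join equation.
\end{abstract}

\maketitle

\section{Introduction}

This paper extends the Mari\~no--Vafa formula from three Hodge classes to five.
The ring of symmetric functions is replaced by the basic representation of an affine Lie algebra,
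and hook lengths are replaced by heights of roots.

Write $\La(w)=w^g-\lambda_1w^{g-1}+\dots+(-1)^g\lambda_g$.
The Mari\~no--Vafa formula \cite{MV} expresses the generating series of the descendant integrals of
$\La(1)\La(\tau)\La(-\tau-1)$ as a sum of Schur functions.
Zhou \cite{Zh} showed that the coefficients of this sum are products over hooks,
proved that it satisfies the cut-and-join equation in $\tau$, and computed its initial value.
This is the combinatorial half of the proof in \cite{LLZ}; another proof is in \cite{OP}.
There are extensions to three partitions \cite{LLLZ}, to orbifolds \cite{Zo},
and, through the Gromov--Witten/Donaldson--Thomas correspondence, to three arbitrary weights \cite{MOOP}.

Products of five Hodge classes whose weights add up to zero occur in the Gromov--Witten theory of
Calabi--Yau fivefolds \cite{BS}.
Giacchetto, Pandharipande and Schuler \cite{GPS} have conjectured formulas for them when every leg has degree one.
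As far as we know, the all-genus evaluations of such integrals proved so far \cite{GPS,HS,Sch}
rest on a reduction to three Hodge classes,
usually by Mumford's relation $\La(w)\La(-w)=(-w^2)^g$.
We study the integrals
\begin{equation}\label{eqn:Five}
\int_{\Mbar_{g,l(\mu)}}
\frac{\La(h)\La(1)\La(-a)\La(-b)\La(-c)}{\prod_{i=1}^{l(\mu)}(1-\mu_i\psi_i/h)},
\qquad h+1=a+b+c,
\end{equation}
where $a,b,c$ are the weights and $h$ is the degree of a simple surface singularity.
In type $A$ one has $c=1$, and these are the Mari\~no--Vafa integrals with $\tau=-a/h$.
In types $D$ and $E$ no two weights are opposite.

Our main result, Theorem \ref{thm:Main}, writes the generating series of (\ref{eqn:Five})
as an explicit ordered product of exponentials of Chevalley generators, applied to the highest weight vector.
Its coefficients at the extremal weights are products over hooks (Theorem \ref{thm:Hook}).
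In type $A$ this gives a new proof of the Mari\~no--Vafa formula.
Type $D$ gives a formula for
$$\La(1)\La(-\tfrac12)\La(\tau)\La(-2\tau)\La(\tau-\tfrac12)$$
with $\tau$ arbitrary, and this formula again has a cut-and-join equation and a simple initial value
(Theorem \ref{thm:Spin}).
The terms of degree one prove the one-point conjecture of \cite{GPS} for these weights and for $E_6,E_7,E_8$,
along the leg of the first weight.
We do not treat five arbitrary weights.

The proof uses no localization.
Mumford's formula and the Witten--Kontsevich theorem produce an element of a loop group.
The string equation gives a difference equation for this element, which takes the place of the cut-and-join equation.
A Weyl group symmetry then fixes the constants in it.

Several ideas come from earlier work.
Kazarian \cite{Kaz} and Alexandrov \cite{Al} related Hodge integrals to the KP hierarchy by a change of variables.
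Building an $ADE$ tau function from KdV tau functions is the method of Givental and Milanov \cite{GM},
and our use of the string equation is that of Kac and Schwarz \cite{KS}.
The numbers $(hn)!\,n!/((an)!(bn)!(cn)!)$ are integral factorial ratios,
whose relation to finite reflection groups is explained in \cite{BH,RV,Bo}.
Closely related spectral curves occur in Chern--Simons theory on Seifert spaces \cite{BE}.

In the last section we turn to Hurwitz numbers.
There we also record a short proof of the conjecture with which \cite{Zh} ends.

\section{Preliminaries}

In this section we fix notation for affine Lie algebras, following \cite{Kac},
and prove the combinatorial results needed later.

\subsection{The basic representation}

Let $\fg$ be a simple Lie algebra of type $A_r$, $D_r$ or $E_r$, and let $G$ be its simply connected group.
We write $\fh$ for a Cartan subalgebra, $H=\exp\fh$, $W$ for the Weyl group, $\Delta_+$ for the positive roots,
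$\rho$ for their half sum and $h$ for the Coxeter number.
Roots have square length $2$, and $\fh$ is identified with its dual.

The affine algebra is the central extension of $\fg[t,t^{-1}]$ by the cocycle $\res(dA,B)$,
where $\res$ is the coefficient of $dt/t$.
It has simple roots $\alpha_0,\dots,\alpha_r$, null root $\delta=\sum\delta_i\alpha_i$,
and Chevalley generators $e_i,f_i$, with $f_0\in t^{-1}\fg$.
Let $V$ be the basic representation, with highest weight $\nu_0$ and highest weight vector $v_0$.
A loop sends $v_0$ into $\bC v_0$ only if it lies in $\fg[t]$, and then it kills $v_0$.
The degree operator $D$ is defined by $Dv_0=0$ and $[D,f_i]=f_i$.
On loops it acts as $-ht\partial_t-\ad\rho$.

The completion $\widehat V$ with respect to degree is acted on by $\fg((t^{-1}))$
and by the prounipotent group $U_-\subset G(\bC[[t^{-1}]])$ attached to the $f_i$.
We write $\cB=HU_+\subset G(\bC[[t]])$ for the Iwahori subgroup.
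Conjugation of operators by a loop $\Theta$ is given by
\begin{equation}\label{eqn:Conj}
\Theta A\Theta^{-1}=\Ad(\Theta)A+\res(\Theta^{-1}d\Theta,A).
\end{equation}

Put $F=f_0+\dots+f_r$.
By Kostant \cite{Kos}, the centralizer $\fa$ of $F|_{t=1}$ is a Cartan subalgebra orthogonal to $\rho$,
and $\Ad(e^{2\pi\ii\rho/h})$ acts on it as a Coxeter element $\sigma$.
Let $t=e^u$.
To an $\fa$-valued series $\eta=\sum_d\eta_dt^{-d/h}$ with $\eta(u+2\pi\ii)=\sigma\eta(u)$ we attach the loop
$$\eta^{\infty}=\Ad(t^{-\rho/h})\eta .$$
Its $d$-th term has degree $d$, and $\eta_0=0$.
These terms span the kernel $\fs$ of $\ad F$ in the loop algebra, and the image of $\ad F$ is a complement to $\fs$.
The central extension of $\fs$ is the principal Heisenberg algebra.
The module $V$ is its Fock space, so $V$ is freely generated from $v_0$ by the elements of $\fs$ of positive degree.

\subsection{Hook lengths}

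The extremal weights of $V$ form the orbit of $\nu_0$ under the affine Weyl group.
They are
\begin{equation}\label{eqn:Extremal}
\nu=\nu_0+\beta-\tfrac12(\beta,\beta)\delta=\nu_0-\sum_ik_i\alpha_i ,
\end{equation}
with $\beta$ in the root lattice of $\fg$.
We normalize the extremal vectors by $v_{s_i\nu}=f_i^mv_\nu/m!$ when $m=(\nu,\alpha_i)>0$,
and write $\langle\nu|$ for the coefficient of $v_\nu$.
The multiset $\cH(\nu)$ of {\em hook lengths} consists of the heights of the positive real roots $\varphi$
with $(\nu,\varphi)<0$, each taken $-(\nu,\varphi)$ times.
Passing from $\nu$ to $s_i\nu$ as above applies $s_i$ to these roots and adds $m$ copies of $\alpha_i$.
In particular $\cH(\nu)$ has $\sum k_i$ elements.

The next result is a $q$-version of hook formulas of Peterson--Proctor type; compare \cite{Na,Ca}.
The conjugation in its proof is familiar from the theory of $q$-opers \cite{KZ}.

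\begin{proposition}\label{prop:Hook}
Let $L=\prod_{i=0}^r\exp(-c_if_i)$, with the factors in any fixed order, and suppose that $q\neq0$ is not a root of unity.
There is a unique $M\in U_-$ with
\begin{equation}\label{eqn:Diff}
M=q^DMq^{-D}\cdot L .
\end{equation}
For some integer $e$, depending only on $\nu$ and the order,
$$\langle\nu|Mv_0\rangle=q^e\prod_ic_i^{k_i}\prod_{k\in\cH(\nu)}\frac1{q^k-1}.$$
\end{proposition}

\begin{proof}
We may assume that all $c_i\ne0$.
Let $\zeta$ lie in the torus with character group $\bZ\nu_0\oplus\bigoplus_i\bZ\alpha_i$,
and suppose that $\zeta^\varphi\neq1$ for all roots $\varphi$.
The equation $M^{-1}\zeta M=\zeta L$ determines $M\in U_-$ degree by degree,
and (\ref{eqn:Diff}) is the case $\zeta=q^{-D}$.
Put $\ell_\nu(\zeta,L)=\langle\nu|M$.
For very general $\zeta$, this functional spans the eigenspace of $\zeta L$ with eigenvalue $\zeta^\nu$
in the graded dual of $V$.

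Since $e_i$ commutes with $f_j$ for $j\neq i$, a multiplication of $2\times2$ matrices gives
$$e^{-xe_i}\,\zeta L\,e^{xe_i}=s_i(\zeta)L',\qquad x=(1-\zeta^{\alpha_i})/c_i,$$
where $L'$ is obtained from $L$ by multiplying each $c_j$ by a power of $\zeta^{\alpha_i}$.
If $m=(\nu,\alpha_i)>0$, it follows that
$$\ell_\nu(\zeta,L)\,e^{xe_i}=x^m\,\ell_{s_i\nu}(s_i\zeta,L').$$
The factor $x^m$ is found by evaluating both sides at $v_{s_i\nu}$.
Now evaluate at $v_0$.
By induction on the degree, $\ell_\nu(\zeta,L)(v_0)$ is a character of $\zeta$ times
$$\prod_ic_i^{k_i}\prod_{\varphi>0,\ (\nu,\varphi)<0}(1-\zeta^{-\varphi})^{(\nu,\varphi)}.$$
This identity of rational functions can be specialized to $\zeta=q^{-D}$.
\end{proof}

\subsection{Shifted symmetry}

Normalized characters of symmetric groups are shifted symmetric functions \cite{KO}.
We need the corresponding statement for $V$.

\begin{proposition}\label{prop:Sym}
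For each $v\in V$ there is a $W$-invariant polynomial $\phi_v$ on $\fh$, with $\phi_{v_0}=1$, such that
$$\langle\nu|e^Fv\rangle=\phi_v(\rho-h\beta)\prod_{k\in\cH(\nu)}\frac1k$$
for all extremal weights (\ref{eqn:Extremal}).
\end{proposition}

\begin{proof}
For $x\in\fh$ put $D_x=D+\rho-x$, and work for the moment modulo constants.
There is a unique $K_x\in U_+$ with $K_x^{-1}(D_x+F)K_x=D+F$, and its components are polynomial in $x$.
Indeed, as in \cite{DS}, one first removes the terms in the image of $\ad F$, one degree at a time.
The remaining terms lie in $\fs$, and they are removed by an element of $\exp\fs$ because $\ad D$ is invertible on $\fs$.
For uniqueness, note that the leading term of an element of the Lie algebra of $U_+$ commuting with $D+F$
lies in both the kernel and the image of $\ad F$.

For any $A$ in the affine Cartan subalgebra we have
\begin{equation}\label{eqn:Back}
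e^{-\alpha_i(A)e_i}(A+F)e^{\alpha_i(A)e_i}=s_i(A)+F .
\end{equation}
For $i\neq0$ this gives $K_x=e^{\alpha_i(D_x)e_i}K_{s_ix}$.
Since $\langle\nu_0|e_i=0$ for $i\ne0$, the polynomial $\phi_v(x)=\langle\nu_0|K_xv\rangle$ is $W$-invariant.

If no root vanishes on $A$, define $M\in U_-$ by $M^{-1}AM=A+F$, and put $\ell_\nu(A)=\langle\nu|M$.
Then $\ell_\nu(D)=\langle\nu|e^F$ and $\ell_{\nu_0}(A)=\langle\nu_0|$.
Exactly as in the previous proof, (\ref{eqn:Back}) gives
$$\ell_\nu(A)\,e^{\alpha_i(A)e_i}=\alpha_i(A)^m\,\ell_{s_i\nu}(s_iA),\qquad m=(\nu,\alpha_i)\geq0 .$$
Let $w$ be the translation with $w\nu_0=\nu$, so that $w^{-1}D=D_{\rho-h\beta}$ up to a constant.
Apply the last identity along a reduced word for $w$, starting from $A=w^{-1}D$.
The exponentials multiply to $K_{\rho-h\beta}$ by uniqueness.
Hence $\langle\nu_0|K_{\rho-h\beta}=\big(\prod_{k\in\cH(\nu)}k\big)\langle\nu|e^F$.
\end{proof}

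Denote the Bernoulli numbers and polynomials by $B_m$ and $B_m(x)$.

\begin{lemma}\label{lm:Power}
For even $m\geq2$, the expression
$$\sum_{k\in\cH(\nu)}k^m+\frac{h^m}{m+1}\sum_ik_i\sum_{\varphi\in\Delta_+}(\varphi,\alpha_i)
B_{m+1}\Big(\frac{\hgt\varphi}{h}\Big)$$
is a $W$-invariant polynomial in $\rho-h\beta$.
\end{lemma}

\begin{proof}
Let $Q$ be a polynomial with $Q(z)-Q(z-1)=B_{m+1}(z)/(m+1)$.
It is even, because $B_{m+1}(1-z)=-B_{m+1}(z)$.
For $\varphi\in\Delta_+$ put $z=\hgt\varphi/h$ and $n=-(\varphi,\beta)=\sum k_i(\varphi,\alpha_i)$.
The roots $\pm\varphi+j\delta$ contribute to $h^{-m}\sum k^m$ the amount
$$\sum_{0\leq j<n}(n-j)(z+j)^m+\sum_{0<j<-n}(-n-j)(z-j)^m=Q(z+n)-Q(z)-n\frac{B_{m+1}(z)}{m+1}.$$
The equality holds because both sides vanish at $n=0,-1$ and have second difference $(z+n)^m$.
Finally $z+n=(\varphi,\rho-h\beta)/h$, so $\sum_\varphi Q(z+n)$ is invariant.
\end{proof}

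\section{The Mari\~no--Vafa Formula for an Affine Dynkin Diagram}

In this section we state the formula, prove it, and work out its first terms.

\subsection{The formula}

Mark one vertex of the Dynkin diagram of $\fg$:
any vertex $a$ in type $A$, and the trivalent vertex in types $D$ and $E$.
Choose simple roots for $(\fg,\fa)$ such that $\sigma=\sigma's_\alpha$,
where $\alpha$ is the marked simple root and $\sigma'$ is a product of the other simple reflections.
The fundamental weight $\omega$ dual to $\alpha$ spans the fixed space of $\sigma'$.
Define $a,b,c$ by the table
$$\begin{array}{c|ccccc}
 & A_r & D_r & E_6 & E_7 & E_8\\ \hline
h & r+1 & 2r-2 & 12 & 18 & 30\\
a,b,c & a,\,h-a,\,1 & 2,\,r-2,\,r-1 & 3,4,6 & 4,6,9 & 6,10,15
\end{array}$$
and put $N=abc/h$.
From the tables of exponents and fundamental weights one reads off
\begin{equation}\label{eqn:Table}
\begin{gathered}
\frac{\det(z-\sigma)}{\det(z-\sigma')}=\frac{(z^h-1)(z-1)}{(z^a-1)(z^b-1)(z^c-1)},\\
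(\omega,\omega)=N,\qquad \sum_{\varphi>0}(\varphi,\omega)=(r+1)N,
\end{gathered}
\end{equation}
where the sum is over the positive roots of $\fa$.

Let
$$\Pi(s)=\Big(\frac{a^ab^bc^c}{h^h}\Big)^s
\frac{\Gamma(1+hs)\Gamma(1+s)}{\Gamma(1+as)\Gamma(1+bs)\Gamma(1+cs)}.$$
For $d\geq1$, let $x_d\in\fa$ be the multiple of the component of $\alpha$ in $\ker(\sigma-e^{-2\pi\ii d/h})$
for which
$$(\alpha,x_d)=2\pi\ii\,h\Res_{s=-d/h}\Pi(s).$$
If that component vanishes, then so does the residue, by Lemma \ref{lm:I} below.
Put $X_d=(x_dt^{-d/h})^\infty\in\fs$ and $X_\mu=X_{\mu_1}\cdots X_{\mu_{l(\mu)}}$.
The element $X_1$ is a nonzero multiple of $F$.
We rescale all $f_i$ by one constant, and all $e_i$ by its inverse, so that $X_1=F$.

In types $D$ and $E$ we have $c=h/2$, so $X_d=0$ for even $d$.
In type $A$, regard $F$ as a matrix.
After interchanging $a$ and $b$ if necessary, $(\alpha,F^d|_{t=1})$ equals $2\ii\sin(\pi ad/h)$
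times the $d$-th power of a constant.
The reflection formula for $\Gamma$ then gives
\begin{equation}\label{eqn:XA}
X_d=\frac{\prod_{k=1}^{d-1}(d\tau+k)}{(d-1)!}F^d,\qquad\tau=-a/h .
\end{equation}

For a nonempty partition $\mu$ define
\begin{align*}
\cC_{g,\mu}&=\frac{(-N)^{l(\mu)-1}}{h^2|\Aut(\mu)|}\int_{\Mbar_{g,l(\mu)}}
\frac{\La(h)\La(1)\La(-a)\La(-b)\La(-c)}{\prod_{i=1}^{l(\mu)}(1-\mu_i\psi_i/h)},\\
\cC&=\sum_{g,\mu}\epsilon^{2g-2+l(\mu)}\cC_{g,\mu}X_\mu .
\end{align*}
In genus zero the integral is $(|\mu|/h)^{l(\mu)-3}$, by convention also for $l(\mu)<3$.
The nonzero $X_d$ are algebraically independent and there are infinitely many of them.
Since the stable integrals are polynomial in the $\mu_i$,
the vector $e^{\cC}v_0$ determines all descendant integrals of this Hodge class.

For the other side we use the series of \cite{GPS},
$$\gamma(x;z)=\exp\sum_{k\geq1}\frac{B_{2k}B_{2k+1}(x)}{2k\,(2k+1)!}z^{2k}.$$
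With $\cS(z)=\sinh(z/2)/(z/2)$, it satisfies
$\gamma(1-x;z)=\gamma(x;z)^{-1}$ and $\gamma(x+1;z)=\cS(xz)\gamma(x;z)$.
For $0\le i\le r$ put
$$\gamma_i=\prod_{\varphi\in\Delta_+}\gamma\Big(\frac{\hgt\varphi}{h};h\epsilon\Big)^{-(\varphi,\alpha_i)}.$$
Products of this shape, formed with Euler's Gamma function, are studied in \cite{CS}.
In types $D$ and $E$, let $m_i$ be half the distance from the vertex $i$ to the vertex $0$.
In type $A$, let $m_i=\min(ib,(h-i)a)/h$.

\begin{theorem}\label{thm:Main}
Let $q=e^\epsilon$, and let
$$L(x)=\prod_{i=0}^r\exp\big(-x\,q^{m_i+1/2}\gamma_if_i\big),$$
where the factors are ordered so that $m_i$ weakly decreases from left to right.
Then
\begin{equation}\label{eqn:Main}
e^{\cC}v_0=\cdots L(q^2)L(q)L(1)\,v_0 .
\end{equation}
\end{theorem}

The infinite product means that the geometric series in $q$ are summed in each degree.
Equivalently, it is the solution $M$ of (\ref{eqn:Diff}) with $L=L(1)$.
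Write $[k]=2\sinh(k\epsilon/2)$.

\begin{theorem}\label{thm:Hook}
In types $D$ and $E$, for every extremal weight $\nu=\nu_0-\sum k_i\alpha_i$,
$$\langle\nu|e^{\cC}v_0\rangle=\prod_i\gamma_i^{k_i}\prod_{k\in\cH(\nu)}\frac1{[k]}.$$
In type $A$ the same holds up to a factor $q^{e(\nu)}$, with $e(\nu)$ rational.
\end{theorem}

\begin{proof}
Theorem \ref{thm:Main} and Proposition \ref{prop:Hook} give the formula up to $q^{e(\nu)}$ in all types.
In types $D$ and $E$ only odd $d$ occur,
so $e^{\cC}v_0$ is invariant under $\epsilon\mapsto-\epsilon$ combined with $(-1)^D$.
The $\gamma_i$ are even in $\epsilon$, so $e(\nu)=0$.
\end{proof}

The proof of Theorem \ref{thm:Main} occupies the next five subsections.

\subsection{An algebraic function}

Consider $\fa$-valued algebraic functions of $t$ that are holomorphic outside $0,1,\infty$.
Call such a function $\eta$ {\em equivariant} if it has a branch on $\operatorname{Re}u>0$ that satisfies
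$\eta(u+2\pi\ii)=\sigma\eta(u)$ and is changed into $s_\alpha\eta$ by a small loop around $u=0$.
We continue this branch through the strip $0<\operatorname{Im}u<2\pi$ to a neighborhood of $t=0$.
There $\eta(u+2\pi\ii)=\sigma'\eta(u)$.

The locally bounded germs with this monodromy form a vector bundle of rank $r$ on ${\mathbb P}^1$.
Each of the three points lowers its degree by half the codimension of the fixed space of the local monodromy.
So the degree is $-\frac12(r+1+(r-1))=-r$.
A global section is constant and fixed by $\sigma$, hence zero.
By Riemann--Roch, $H^1$ vanishes as well.
Therefore {\em there is exactly one equivariant function with prescribed polar parts at $0,1,\infty$}.

Let $I$ be the one whose only polar part is $\alpha(2u)^{-1/2}$, at $u=0$.
For $k\in\bZ$ put $J_k=(-\partial_u)^k\alpha(2u)^{-1/2}$, a multiple of $\alpha u^{-k-1/2}$.
Also put
$$R(z)=\sum_jR_jz^j=\exp\sum_{m\ \mathrm{odd}}\frac{B_{m+1}}{m(m+1)}
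\big(h^{-m}+1-a^{-m}-b^{-m}-c^{-m}\big)z^m .$$

\begin{lemma}\label{lm:I}
We have $\int_0^\infty e^{-su}(\alpha,I)\,du=2\pi\sqrt N\,\Pi(s)$.
Moreover
\begin{align*}
I&=\frac{\sqrt N}{\ii\,h}\sum_{d\geq1}x_dt^{-d/h}&&\text{near }t=\infty,\\
I&=\sum_{j\geq0}(-1)^jR_jJ_{-j}+I^\perp&&\text{near }u=0,\\
I&=-\ii\,\omega/\sqrt N&&\text{at }t=0,
\end{align*}
where $I^\perp$ is holomorphic and orthogonal to $\alpha$.
\end{lemma}

\begin{proof}
Let $\cI_\pm(s)$ be the integrals of $e^{-su}I\,du$ over the positive and the negative real axis.
They are holomorphic for $\operatorname{Re}s>-1/h$ and for $\operatorname{Re}s<0$ respectively.
Put $z=e^{2\pi\ii s}$.
Cauchy's theorem for the strip gives $(z-\sigma)\cI_+=-(z-\sigma')\cI_-$.
Since $\sigma-\sigma'=\sigma\alpha\,(\alpha,\cdot)$ has rank one,
$$(\alpha,\cI_+)=-\frac{\det(z-\sigma')}{\det(z-\sigma)}(\alpha,\cI_-).$$
By (\ref{eqn:Table}) and the reflection formula, this says that
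$$(\alpha,\cI_+(s))/\Pi(s)=-2\pi\ii\,Ns\,\Pi(-s)\,(\alpha,\cI_-(s)).$$
We have $\cI_\pm=O(|s|^{-1/2})$ and $\Pi(s)\sim(2\pi Ns)^{-1/2}$.
So the left side is holomorphic and bounded for $\operatorname{Re}s\geq-1/(2h)$,
and the right side is for $\operatorname{Re}s\leq-1/(2h)$.
Both are therefore constant, and $s\to+\infty$ shows that the constant is $2\pi\sqrt N$.

The component of $I$ orthogonal to all $\sigma^k\alpha$ is equivariant and bounded, hence zero.
So the coefficients of $I$ at infinity are multiples of the components of $\alpha$,
and they are read off from the poles of $\cI_+$.
The expansion at $u=0$ follows from Watson's lemma and Stirling's series $\Pi(s)\sim(2\pi Ns)^{-1/2}R(1/s)$.
The value at $t=0$ is fixed by $\sigma'$ and equals $-\lim_{s\to0^-}s\,\cI_-(s)$, which gives the last formula.
\end{proof}

Put
$$y=\frac{\ii}{\sqrt N}\int_u^\infty I\,du=\sum_d\frac{x_d}{d}t^{-d/h},\qquad S=\sum_d\frac{X_d}{d^2}.$$
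Then $S/\epsilon$ is the part of $\cC$ with $(g,l(\mu))=(0,1)$.
Since $\Pi(0)=1$, we have near $u=0$
\begin{equation}\label{eqn:y}
y=\pi\ii\,\alpha+y_1+y^\perp,\qquad y_1=\frac{\ii}{\sqrt N}\sum_j(-1)^jR_jJ_{-1-j},
\end{equation}
with $y^\perp$ holomorphic and orthogonal to $\alpha$.
A loop around $u=0$ changes $y$ into $s_\alpha y+2\pi\ii\,\alpha$, and $e^{2\pi\ii\alpha}=1$ in $G$.
Near $t=0$ we have $y=-\omega u/N+\text{const}+o(1)$.

\subsection{A frame}

Embed $SL_2$ in $G$ as the subgroup of the root $\alpha$, with $\operatorname{diag}(1,-1)\in\fsl_2$ going to $\alpha$.
The embedding is unique up to conjugation by $\exp\fa$.
Let
$$\Psi=\frac1{\sqrt2}\begin{pmatrix}u^{-1/4}&-u^{-1/4}\\u^{1/4}&u^{1/4}\end{pmatrix},
\qquad\text{so that}\qquad
\Ad(\Psi)(\alpha u^{1/2})=\begin{pmatrix}0&1\\u&0\end{pmatrix}.$$
The monodromy of $\Psi$ is right multiplication by a lift of $s_\alpha$, and $\Psi^{-1}d\Psi$ is orthogonal to $\fa$.

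\begin{lemma}\label{lm:Frame}
For a suitable embedding of $SL_2$, there is a multivalued holomorphic map $\Phi:\bC\setminus\{0,1\}\to G$
with the following properties.
Its monodromies are right multiplications by constant lifts of elements of the Weyl group of $\fa$,
and $\Ad(\Phi)\eta$ is single valued for every equivariant $\eta$.
Moreover:
\begin{enumerate}
\item[(i)] near $t=\infty$, $\Phi=M_0^{-1}t^{-\rho/h}$ with $M_0\in U_-$;
\item[(ii)] near $u=0$, $\Phi=\Phi_1\Psi$ with $\Phi_1$ holomorphic;
\item[(iii)] near $t=0$, $\Phi=\Phi_0t^{-\xi}g_0e^{\varkappa y}$, where $\Phi_0\in\cB$, $g_0\in G$, $\varkappa\in\bC$,
the point $\xi\in\fh$ lies in the open fundamental alcove, and $\omega'=\Ad(g_0)\omega$ lies in $\fh$;
\item[(iv)] if $\eta$ is equivariant and bounded at $t=0$, then $(\Phi^{-1}d\Phi,\eta)$ has no residue there.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $\sigma'^{-1}$ is a Coxeter element of the Levi subgroup centralizing $\omega$.
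A lift of it to the derived group is regular there and has finite order \cite{Kos}.
After multiplication by $e^{2\pi\ii x\omega}$, with $x$ real and generic, it is regular in $G$.
It then equals $g_0^{-1}e^{-2\pi\ii\xi}g_0$, with $\xi$ and $g_0$ as in (iii).

Take the flat $G$-bundle with this monodromy at $0$ and with the monodromy of $\Psi$ at $1$.
Its monodromy at infinity lifts $\sigma^{-1}$.
Since $1-\sigma$ is invertible, this lift is conjugate under $\exp\fa$ to $e^{-2\pi\ii\rho/h}$.
After conjugating all the data we may assume that they are equal.
The local models $t^{-\xi}g_0$, $\Psi$ and $t^{-\rho/h}$ extend the bundle to ${\mathbb P}^1$,
and the extension is algebraically trivial over $\bC$.
A trivialization gives $\Phi$ satisfying (ii), and (iii) with $\varkappa=0$.
By the Birkhoff decomposition, after left multiplication by a polynomial element of $\cB$ we have
$\Phi=\dot vM_0^{-1}t^{-\rho/h}$ at infinity.
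Here $M_0\in U_-$, and $\dot v$ is a chosen lift of an element $v$ of the affine Weyl group, with $\dot1=1$.

Let $\eta\ne0$ be equivariant with a single polar term, a multiple of $t^{1/h}$ at infinity.
Then $\Ad(\Phi)\eta$ is a polynomial loop.
It lies in the Lie algebra of $\cB$, which consists of the loops $A$ with $\Ad(t^\xi)A$ bounded at $0$.
The term of lowest degree in $\Ad(M_0^{-1})\eta^\infty$ is a nonzero semisimple combination of the $e_i$.
Every $e_i$ occurs in it, since otherwise it would be nilpotent.
Hence $v\alpha_i>0$ for all $i$, so $v=1$.
This proves (i).

Finally replace $\Phi$ by $\Phi e^{\varkappa y}$.
This preserves (i).
It preserves (ii) after a change of embedding, because $\Ad(\Psi)(y-y|_{u=0})$ is holomorphic.
The residue in (iv) depends only on $\eta|_{t=0}\in\bC\omega$, and it changes by $-\varkappa(\omega,\eta|_{t=0})/N$.
So one value of $\varkappa$ removes it.
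\end{proof}

\subsection{From Hodge integrals to the loop group}

Let $\Omega_g=\prod_ww^{-g}\La(w)$, where $w$ runs over $h,1,-a,-b,-c$.
Put $\hbar=-\ii\sqrt N\,h\epsilon$, $T(z)=\sum_{k\ge0}T_kz^k$ and $\partial_k=\partial/\partial T_k$, and let
$$Z(T)=\exp\sum_{\substack{n\geq1\\2g-2+n>0}}\frac{\hbar^{2g-2+n}}{n!}
\int_{\Mbar_{g,n}}\Omega_g\prod_{i=1}^nT(\psi_i).$$
Write $I_k=(-\partial_u)^kI$.
Since $\hbar^2=-habc\,\epsilon^2$, Lemma \ref{lm:I} gives
\begin{equation}\label{eqn:Split}
e^{\cC}=e^{S/\epsilon}\,Z(I_0^\infty,I_1^\infty,\dots)\,e^{S_2},\qquad
S_2=-\frac N{2h}\sum_{d,d'}\frac{X_dX_{d'}}{d+d'} .
\end{equation}

Let $Z_1(T)$ be obtained from $Z$ by replacing $\Omega_g$ with $1$ and $T(z)$ with $T(z)+z(1-R(z))/\hbar$,
and then dividing by the value at $T=0$.
Both $Z$ and $Z_1$ lie in $1+\hbar\,\bC[T][[\hbar]]$.
Mumford's formula \cite{Mum}, in the form given in \cite{FP,Gi}, says that $Z=\cG Z_1$
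up to a factor independent of $T$.
Here
$$(\cG P)(T)=\big(e^{\frac12\sum E_{kl}\partial_k\partial_l}P\big)(RT),\qquad
\sum_{k,l}E_{kl}z^kw^l=\frac{1-R(z)R(w)}{z+w}.$$
By the Witten--Kontsevich theorem \cite{Kon}, $Z_1$ is a tau function of the KdV hierarchy.
It satisfies the string equation
\begin{equation}\label{eqn:String}
\Big(\frac12T_0^2+\sum_kT_{k+1}\partial_k-\frac1\hbar\sum_kR_k\partial_k\Big)Z_1=0 .
\end{equation}

\begin{lemma}\label{lm:Local}
There is $\Theta_1\in\exp\big(\hbar\,u^{-1}\fsl_2[u^{-1}][[\hbar]]\big)$ with the following properties.
\begin{enumerate}
\item[(i)] In the basic representation of $\fg((u))$, the vector $Z(\Ad(\Psi)I_0,\Ad(\Psi)I_1,\dots)v_0$
is a multiple of $\Theta_1v_0$.
\item[(ii)] With $\Xi_1=\Theta_1^{-1}\Psi$, the series
$\cA=h\epsilon\,(\partial_u\Xi_1)\Xi_1^{-1}+\Ad(\Xi_1)y_1$ has no pole at $u=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The loops $\Ad(\Psi)J_k$ span the principal Heisenberg algebra of $\fsl_2((u))$.
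The $\fsl_2((u))$-submodule generated by $v_0$ is therefore $\bC[T]$.
For $k\geq0$, $\Ad(\Psi)J_k$ acts on it as $T_k$, and $\Ad(\Psi)J_{-1-k}$ acts as $(-1)^{k+1}\partial_k$.
As $J_k=(2k-1)!!\,\alpha(2u)^{-k-1/2}$, this is the usual normalization of the KdV times.
In it the tau functions with constant term $1$ form the orbit of $v_0$ under $\exp(u^{-1}\fsl_2[[u^{-1}]])$
\cite[Ch.~14]{Kac}, \cite{KS}.
Thus $Z_1=\Theta_1v_0$.
By induction on the order in $\hbar$, the coefficients of $\log\Theta_1$ are polynomial in $u^{-1}$,
because those of $Z_1$ are polynomial in $T$.

The function $I^\perp$ and its derivatives commute with $\fsl_2((u))$ and kill $v_0$, so they act on $\bC[T]$ by zero.
By Lemma \ref{lm:I} and $R(z)R(-z)=1$, the loop $\sum_{j\leq k}R_j\Ad(\Psi)I_{k-j}$ acts as
$$T_k+\sum_{l\geq0}\sum_{j\leq k}(-1)^{k-j}R_jR_{k+l+1-j}\,\partial_l=T_k-\sum_lE_{kl}\partial_l .$$
Hence $\cG\circ\Ad(\Psi)I_k=T_k\circ\cG$.
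Since $\cG$ is invertible and $\cG1=1$, (i) follows.

Let $\mathsf L$ be the Sugawara operator of $\fsl_2((u))$ that acts on loops as $-\partial_u$; it kills $v_0$.
The operators $\mathsf L+(\partial_u\Psi)\Psi^{-1}$ and $\frac12T_0^2+\sum T_{k+1}\partial_k$
both have commutator $\Ad(\Psi)J_{k+1}$ with $\Ad(\Psi)J_k$, for all $k\in\bZ$.
So they differ by a scalar.
By (\ref{eqn:y}), the last term of (\ref{eqn:String}) is $\Ad(\Psi)y_1/(h\epsilon)$.
Conjugating (\ref{eqn:String}) by $\Theta_1$, we find that $(\mathsf L+\cA/(h\epsilon))v_0$ is a multiple of $v_0$.
This proves (ii).
\end{proof}

Working order by order in $\hbar$, factor
\begin{equation}\label{eqn:Factor}
\Phi_1\Theta_1\Phi_1^{-1}=\Theta\,\Theta_+,\qquad
\Theta\in\exp\big(\hbar\,\fg[(t-1)^{-1}][[\hbar]]\big),\quad
\Theta_+\in\exp\big(\hbar\,\fg[[u,\hbar]]\big).
\end{equation}
We may multiply $\Theta$ on the right by a factor independent of $t$.
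By the Gauss decomposition, we can choose it so that $\Theta\in U_-$ at $t=\infty$ and $\Theta\in\cB$ at $t=0$.

\begin{proposition}\label{prop:Orbit}
We have $e^{\cC}v_0=Mv_0$, where $M=e^{S/\epsilon}M_0\Theta$.
\end{proposition}

\begin{proof}
The algebra $\fg[t,(t-1)^{-1}]$ acts on $\widehat V$ by expansion at infinity.
The submodule $V_1$ generated by $v_0$ is the image of $V$ under the exponential of the Sugawara operator
for $-\partial_t$.
So $V_1$ is a basic representation for the variable $t-1$, and hence for $\fg((u))$.
Let $\eta$ be equivariant and bounded at $t=0$.
Then $\Ad(\Phi)\eta\in\fg[t,(t-1)^{-1}]$.
By (\ref{eqn:Conj}), Lemma \ref{lm:Frame} and the residue theorem, we have on $V_1$
\begin{equation}\label{eqn:Ward}
M_0^{-1}\,\eta^\infty M_0=\Ad(\Phi)\eta+\Res_{t=1}(\Phi^{-1}d\Phi,\eta)=\Phi_1\,(\Ad(\Psi)\eta)\,\Phi_1^{-1}.
\end{equation}

First let the only polar part of $\eta$ be $xt^{d/h}$ at infinity, and put $A=(xt^{d/h})^\infty$.
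By (\ref{eqn:Ward}), $\eta^\infty$ kills $M_0v_0$.
Comparing polar parts shows that $\partial_u\eta-(d/h)\eta=CI$ for some constant $C$.
The expansion at $u=0$ gives $C=\Res_{t=1}(d\eta,I)$.
By the residue theorem this is the central commutator $[A,I^\infty]$.
Solving for the coefficients of $\eta$ at infinity, we get
$$\eta^\infty=A+\frac Nh[A,X_d]\sum_{d'}\frac{X_{d'}}{d+d'}=A-[A,S_2].$$
Thus $e^{-S_2}M_0v_0$ is killed by all elements of $\fs$ of negative degree, and $M_0v_0=e^{S_2}v_0$.

Now take $\eta=I_k$ in (\ref{eqn:Ward}).
By Lemma \ref{lm:Local} and (\ref{eqn:Factor}),
the vector $Z(I_0^\infty,I_1^\infty,\dots)M_0v_0$ is a multiple of $M_0\Phi_1\Theta_1v_0$, and hence of $M_0\Theta v_0$.
The coefficient of $v_0$ shows that it equals $M_0\Theta v_0$.
The proposition now follows from (\ref{eqn:Split}).
\end{proof}

\subsection{The difference equation}

\begin{theorem}\label{thm:Diff}
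The element $M$ satisfies (\ref{eqn:Diff}), where $L=\prod_{i=0}^r\exp(-c_if_i)$ in some order,
$c_i\in1+\epsilon\,\bC[[\epsilon]]$, and
\begin{equation}\label{eqn:Null}
\sum_i\delta_i\log c_i\in\bC\epsilon .
\end{equation}
\end{theorem}

\begin{proof}
Put $\Xi=\Theta^{-1}\Phi$ and
$$L=q^{-\rho}\,\Xi(u-h\epsilon)\,e^{-Y}\,\Xi(u)^{-1},\qquad Y=\int_0^1y(u-sh\epsilon)\,ds .$$
In a faithful representation of $G$ this is a power series in $\epsilon$.
By the monodromy of $\Phi$ and $y$, its coefficients are single valued on $\bC\setminus\{0,1\}$.
We examine the three singular points.

At $t=\infty$ we have $\Xi=(M_0\Theta)^{-1}t^{-\rho/h}$ and $Y^\infty=(q^DSq^{-D}-S)/\epsilon$.
Hence $L=(q^DMq^{-D})^{-1}M\in U_-$, which is (\ref{eqn:Diff}).

At $t=1$ we have $\Xi=\Theta_+\Phi_1\Xi_1$.
The terms $\pi\ii\,\alpha+y^\perp$ of (\ref{eqn:y}) contribute to $e^{-Y}$ a regular factor that commutes with $SL_2$.
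Apart from regular factors, $L$ is therefore the value at $s=1$ of
$$K(s)=\Xi_1(u-sh\epsilon)\exp\Big(-\int_0^sy_1(u-s'h\epsilon)\,ds'\Big)\Xi_1(u)^{-1}.$$
We have $\partial_sK=-\cA(u-sh\epsilon)K$ and $K(0)=1$.
By Lemma \ref{lm:Local}, $L$ has no pole at $t=1$.

At $t=0$ put $\Xi_0=\Theta^{-1}\Phi_0\in\cB$.
Then
$$L=q^{-\rho}\,\Xi_0(q^{-h}t)\,q^{h\xi}\cdot t^{-\xi}g_0\,e^{\widetilde Y}g_0^{-1}t^{\xi}\cdot\Xi_0(t)^{-1},$$
where
$$\widetilde Y=-Y+\varkappa\big(y(u-h\epsilon)-y(u)\big)=\omega u/N+y_0+\varkappa'\epsilon\,\omega+\tilde y .$$
Here $y_0\in\fa$ and $\varkappa'\in\bC$ do not depend on $\epsilon$,
and $\tilde y$ is a series in positive fractional powers of $t$ with monodromy $\sigma'$.
The term $\tilde y$ contributes a factor in $U_+$.
Since $L$ and all the other factors are single valued, so is
$$\dot w=t^{\omega'/N-\xi}\,\bar w\,t^\xi,\qquad\bar w=g_0e^{y_0}g_0^{-1}.$$
This means that $\bar w$ conjugates the regular element $e^{2\pi\ii\xi}$ into $H$.
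So $\bar w$ normalizes $H$; it also fixes $\omega'$.
Hence $\dot w=t^{\beta}\bar w$ represents an element $w$ of the affine Weyl group,
where $\beta=\omega'/N-\xi+\bar w\xi$ and $(\beta,\omega')=1$.
We have shown that
\begin{equation}\label{eqn:Bruhat}
L\in U_+\,\zeta\,\dot w\,e^{\epsilon x}\zeta^{-1}\,U_+
\end{equation}
for some $\zeta\in H(\bC[[\epsilon]])$ and some $x\in\fh$ independent of $\epsilon$.
In particular $L$ is a polynomial in $t^{-1}$.

Next we identify $w$.
It translates the line through $\xi$ in the direction $\omega'$ by $-\omega'/N$.
So the segment from $\xi$ to $w^n\xi$ crosses $n\,\ell(w)$ walls.
Counting the walls root by root, and using (\ref{eqn:Table}), this number is also $n(r+1)+O(1)$.
Hence $\ell(w)=r+1$.
Since $w$ has infinite order, a reduced word for it contains every simple reflection.
Therefore $w=s_{i_0}\cdots s_{i_r}$ with distinct indices.

Over the field $\bC((\epsilon))$, every point of $\cB\dot w\cB/\cB$ is represented by a product
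whose $j$-th factor is either an exponential of $f_{i_j}$ or a lift of $s_{i_j}$.
As the indices are distinct, such a product lies in $U_-\dot v$, where $v$ is the product of the reflections used.
Since $L\in U_-$, no reflection is used, and $L=\prod_j\exp(-c_{i_j}f_{i_j})$.
The term of degree one in $\log M$ is $F/\epsilon+O(1)$.
By (\ref{eqn:Diff}) it is also $\sum c_if_i/(q-1)$.
So $c_i\in1+\epsilon\,\bC[[\epsilon]]$.

It remains to prove (\ref{eqn:Null}).
For an element of $U_+\dot w\zeta_1U_+$ with $\zeta_1\in H$, let $\chi$ be the value of the character $\omega'$ on $\zeta_1$.
Since $\bar w$ fixes $\omega'$, the function $\chi$ is invariant under conjugation by $H$.
By (\ref{eqn:Bruhat}), $\chi(L)=e^{\epsilon(x,\omega')}$.
On the other hand, $L$ is $H$-conjugate to the loop obtained from $L|_{\epsilon=0}$ by the substitution
$t\mapsto t/z$, where $z=\prod c_i^{\delta_i}$.
Therefore $\chi(L)=z^{-(\beta,\omega')}=z^{-1}$.
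\end{proof}

\subsection{The constants}

We now complete the proof of Theorem \ref{thm:Main} by finding the order of the factors and the $c_i$.

Suppose that a factor $E=\exp(-c_if_i)$ with $i\neq0$ commutes with all the factors on its right.
Replacing $M$ by $ME^{-1}$ moves this factor to the far left of $L$ and multiplies $c_i$ by $q$.
It preserves $Mv_0$, the relation (\ref{eqn:Null}), and the regularity of $e^{-S/\epsilon}M$ at $\epsilon=0$.
Between two moves of a vertex each of its neighbors must be moved, and the vertex $0$ is never moved.
So the process stops, and then every vertex $i\neq0$ has a neighbor whose factor stands on its right.

Define $m_i'$ by $c_i/(q-1)=1/\epsilon+m_i'+O(\epsilon)$.
The coefficient of $f_0v_0$ in $e^{\cC}v_0$ is odd in $\epsilon$, so $m_0'=0$.
Let $i$ and $j$ be adjacent, with the factor of $i$ on the left.
By (\ref{eqn:Diff}), the coefficient of $[f_i,f_j]$ in $\log M$ is
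$$\frac{c_ic_j}{2(1-q^2)}=-\frac1{4\epsilon}+O(1).$$
Since $e^{-S/\epsilon}M$ is regular, the same coefficient is $(s_{ij}+2m_j'-2m_i')/(4\epsilon)+O(1)$,
where $s_{ij}$ is the coefficient of $[f_i,f_j]$ in $X_2$.
Hence
$$m_i'-m_j'=(1+s_{ij})/2 .$$
In types $D$ and $E$ the diagram is a tree, so $j$ is the end of the edge nearer to $0$.
Also $X_2=0$, so $m_i'=m_i$.
In type $A$, (\ref{eqn:XA}) gives $X_2=(1-2a/h)\sum_j[f_{j+1},f_j]$.
Going around the cycle, $m_j'$ first rises in steps of $b/h$ and then falls in steps of $a/h$.
It returns to $0$, so it turns at the vertex $a$, and again $m_i'=m_i$.
In all types the order is that of Theorem \ref{thm:Main}, up to commuting factors,
and $\log c_i=(m_i+\frac12)\epsilon+O(\epsilon^2)$.

For the higher terms, note that $2g-2+l(\mu)+|\mu|$ is positive unless $(g,\mu)=(0,(1))$,
and that it takes each value finitely often.
So $\epsilon^De^{\cC}v_0=e^Fv$ with $v\in v_0+\epsilon V[[\epsilon]]$.
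Propositions \ref{prop:Hook} and \ref{prop:Sym} give, for a rational number $e$ depending on $\nu$,
$$q^{e}\prod_ic_i^{k_i}\prod_{k\in\cH(\nu)}\cS(k\epsilon)^{-1}=\phi_v(\rho-h\beta).$$
Take logarithms, and use $\log\cS(z)=\sum_{m\geq2}B_mz^m/(m\cdot m!)$ and Lemma \ref{lm:Power}.
Fix $m\geq2$, and let $d_i$ be the coefficient of $\epsilon^m$ in $\log(c_i/\gamma_i)$.
We find that $\sum_id_ik_i$ is a $W$-invariant polynomial in $\rho-h\beta$.
It has degree at most two and vanishes at $\beta=0$.
It is therefore a multiple of
$$\frac{|\rho-h\beta|^2-|\rho|^2}{2h}=\sum_ik_i .$$
The $k_i$ are linearly independent functions of $\beta$, so all the $d_i$ are equal.
Finally $\sum\delta_id_i=0$, by (\ref{eqn:Null}) and $\prod\gamma_i^{\delta_i}=1$.
Hence $d_i=0$, and $c_i=q^{m_i+1/2}\gamma_i$.
This proves Theorem \ref{thm:Main}. \qed

\subsection{Low degree examples}\label{sec:Examples}

In types $D$ and $E$, let $\theta$ be the highest root.
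The heights of the roots with $(\varphi,\theta)=1$ form the three strings $k,k+1,\dots,h-1-k$, for $k=1,a,b$.
Using the two functional equations of $\gamma$, the case $\nu=\nu_0-\alpha_0$ of Theorem \ref{thm:Hook} becomes
\begin{equation}\label{eqn:GPS}
\sum_{g\ge0}\epsilon^{2g}\cC_{g,(1)}=\frac{\gamma_0}{\cS(\epsilon)}=\prod_{x=-1,a,b,c}\gamma(x/h;h\epsilon).
\end{equation}
This is the one-point formula conjectured in \cite[Conjecture 1.1 and Theorem 1.3]{GPS},
for the weights $(h,1,-a,-b,-c)$.

For $E_8$ the right side is $1+\frac56\epsilon^2+\frac{91}{36}\epsilon^4+\cdots$.
Thus
$$\int_{\Mbar_{2,1}}\frac{\Lambda_2^\vee(30)\Lambda_2^\vee(1)\Lambda_2^\vee(-6)\Lambda_2^\vee(-10)\Lambda_2^\vee(-15)}
{1-\psi_1/30}=2275 .$$
The same value follows from the known integrals $\frac1{1152}$, $\frac1{480}$, $\frac7{5760}$, $\frac1{2880}$ of
$\psi_1^4$, $\psi_1^3\lambda_1$, $\psi_1^2\lambda_2$, $\psi_1\lambda_1\lambda_2$.

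In degree two, let $j$ be the neighbor of the vertex $0$.
Then
$$\sum_{g\ge0}\epsilon^{2g}\cC_{g,(1,1)}=\frac{\gamma_0\gamma_j}{[1][2]}-\frac{\gamma_0^2}{2[1]^2}.$$
For $E_8$ we have $\gamma_0=1+\frac78\epsilon^2+\cdots$ and $\gamma_j=1+\frac12\epsilon^2+\cdots$.
The constant term is then $-\frac14$, in agreement with $\cC_{0,(1,1)}=-N/(4h)$.

\begin{remark}
Marking another vertex of a diagram of type $E$ gives other integral factorial ratios,
some with seven or nine factors.
The count of walls in the proof of Theorem \ref{thm:Diff} then exceeds $r+1$,
and we have no closed formula for $L$ in those cases.
\end{remark}

\section{Related Results for Symmetric Groups and Hurwitz Numbers}

In this section we let the rank tend to infinity in types $A$ and $D$.
In a fixed degree all weights of $V$ then become extremal, so Theorem \ref{thm:Hook} gives the whole series.

\subsection{Linear characters}

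In type $A$ and in degrees less than $h$, the boson--fermion correspondence \cite[Ch.~14]{Kac}
identifies $F^d$ with the power sum $p_d$, and the extremal vectors with the Schur functions $s_\nu$.
The multiset $\cH(\nu)$ consists of the usual hook lengths.
Since $\prod_{k=0}^{h-1}\gamma(k/h;z)=1$, all $\gamma_i$ equal $1$.
By (\ref{eqn:XA}),
$$\epsilon^De^{\cC}v_0=e^{p_1}\big(1+\tfrac14(2\tau+1)\epsilon p_2+O(\epsilon^2)\big).$$
The coefficients of $s_\nu$ in $p_2e^{p_1}$ and in $e^{p_1}$ have ratio $\kappa_\nu=\sum_i\nu_i(\nu_i-2i+1)$
\cite[Proposition 2.1]{Zh}.
This determines $e(\nu)$, and Theorem \ref{thm:Hook} reads
$$e^{\cC}=\sum_\nu\frac{e^{(\tau+\frac12)\kappa_\nu\epsilon/2}}{\prod_{k\in\cH(\nu)}[k]}\,s_\nu .$$
By homogeneity and Mumford's relation, each coefficient on the left is a polynomial in $\tau=-a/h$ alone.
So the identity holds for all $\tau$.
After the substitutions $\epsilon=\ii\,\lambda$ and $p_d\mapsto\ii^{\,d}p_d$,
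it is the Mari\~no--Vafa formula in the hook form of \cite{Zh}.

\subsection{Projective characters and the cut-and-join equation}

For a partition $\nu$ with distinct parts, let $P_\nu\in{\mathbb Q}[p_1,p_3,\dots]$ be the Schur $P$-function.
Up to normalization, its coefficients are projective characters of the symmetric group \cite[III.8]{Mac}.
For a partition $\mu$ with odd parts put
\begin{align*}
\cC^{\rm sp}_{g,\mu}(\tau)={}&\frac{(\tau-\frac12)^{l(\mu)-1}}{\tau^{2g}|\Aut(\mu)|}
\prod_{i=1}^{l(\mu)}2^{1-\mu_i}\binom{\mu_i\tau-\frac12}{(\mu_i-1)/2}\\
&\cdot\int_{\Mbar_{g,l(\mu)}}
\frac{\La(1)\La(-\frac12)\La(\tau)\La(-2\tau)\La(\tau-\frac12)}{\prod_{i=1}^{l(\mu)}(1-\mu_i\psi_i)},
\end{align*}
where the integral is $|\mu|^{l(\mu)-3}$ in genus zero.
Let
$$\cC^{\rm sp}=\sum_{g,\mu}\epsilon^{2g-2+l(\mu)}\cC^{\rm sp}_{g,\mu}(\tau)\,p_\mu,\qquad
A_k(\tau)=\frac{\gamma(2k\tau;\epsilon/\tau)}{\gamma(2k\tau;\epsilon/(2\tau))}.$$
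For odd $j$, let $\mathsf K_j$ be the spin cut-and-join operator (see \cite{GKL}),
normalized by $\mathsf K_jP_\nu=(\sum_i\nu_i^j)P_\nu$.

\begin{theorem}\label{thm:Spin}
For all $\tau\neq0$,
\begin{equation}\label{eqn:Spin}
e^{\cC^{\rm sp}}=\sum_{\nu}\ \prod_{i<j}\frac{[\nu_i-\nu_j]}{[\nu_i+\nu_j]}
\prod_i\frac{A_{\nu_i}(\tau)}{[1][2]\cdots[\nu_i]}\ P_\nu ,
\end{equation}
where the sum is over partitions with distinct parts.
The expansion $\partial_\tau\log A_k=\sum_jb_j(\epsilon,\tau)k^j$ contains only odd powers of $k$, and
$$\frac{\partial}{\partial\tau}e^{\cC^{\rm sp}}=\sum_{j\ \mathrm{odd}}b_j(\epsilon,\tau)\,\mathsf K_j\,e^{\cC^{\rm sp}},
\qquad
\cC^{\rm sp}\big|_{\tau=1/2}=\sum_{d\ \mathrm{odd}}\frac{2^{1-d}p_d}{d\,[d]} .$$
\end{theorem}

\begin{proof}
The coefficients of both sides of (\ref{eqn:Spin}) are Laurent polynomials in $\tau$.
So it suffices to fix a degree and to take $\tau=1/h$ in type $D_r$, with $r$ large.
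Number the diagram so that $0$ and $1$ are joined to the chain $2,3,\dots$.

In the given degree $V$ agrees with a half-spin representation.
Its weights are indexed by shifted diagrams $\nu$.
The generators $f_0$ and $f_1$ add the diagonal boxes, and $f_{k+1}$ adds the boxes of content $k\geq1$.
The hook lengths in row $i$ are the $\nu_i+\nu_j$ with $j>i$,
together with the numbers $1,\dots,\nu_i$ other than the $\nu_i-\nu_j$.
The neutral fermion correspondence \cite{DJKM,You} identifies $v_\nu$ with $P_\nu$,
and the odd power $F^d$, taken in the vector representation, with $p_d$.
The scalars in this identification are fixed by the Pieri rule for $p_1P_\nu$,
and by the fact that $v_{(d)}$ has coefficient $1$ in $F^dv_0$, as $P_{(d)}$ has in $p_d$.

Let $d=2k+1$.
In the vector representation $\alpha$ is a difference $\varepsilon-\sigma^{r-2}\varepsilon$ of two weights, up to sign.
So, up to the $d$-th power of a constant, $(\alpha,F^d|_{t=1})$ equals $2\cos(\pi d\tau)$.
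By the duplication formula, $\Pi(s/h)$ is an exponential function of $s$ times
$$\frac{\Gamma(\frac12+\frac s2)}{\Gamma(\frac12+\tau s)\,\Gamma(1+(\frac12-\tau)s)} .$$
This ratio has residue $\frac2\pi(-1)^k\cos(\pi d\tau)\binom{d\tau-1/2}{k}$ at $s=-d$.
With the normalization $X_1=F$ we obtain $X_d=2^{1-d}\binom{d\tau-1/2}{k}p_d$.
Dividing the five weights by $h$ now shows that $\cC=\cC^{\rm sp}$.

It remains to compute the $\gamma_i$.
In the standard coordinates $\varepsilon_j$ of $\fh$ we have $\rho_j=r-j$.
The numbers $\pm\rho_j$ run through all residues modulo $h$, with $0$ and $h/2$ taken twice.
All second arguments being $h\epsilon$, this gives
$$\prod_{\varphi\in\Delta_+}\gamma\Big(\frac{\hgt\varphi}h\Big)^{(\varphi,\varepsilon_{k+1})}
=\frac{\gamma(2k\tau)}{\gamma(k\tau)\gamma(k\tau+\frac12)}=A_k .$$
Here we used $\gamma(x;z)\gamma(x+\frac12;z)=\gamma(2x;z/2)$.
Hence $\gamma_0=\gamma_1=A_1$ and $\gamma_{k+1}=A_{k+1}/A_k$, so a row of length $k$ contributes $A_k$.
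Now (\ref{eqn:Spin}) is Theorem \ref{thm:Hook}.

The only even power of $x$ in $B_{2n+1}(x)$ is $x^{2n}$, and its contribution to $\log A_k$ does not depend on $\tau$.
Differentiating (\ref{eqn:Spin}) therefore gives the cut-and-join equation.
At $\tau=\frac12$ only $l(\mu)=1$ contributes, and $\tau^{-2g}$ times the Hodge class is $(-1)^g\lambda_g$.
The initial value then follows from the formula for $\int\lambda_g\psi_1^{2g-2}$ in \cite{FP}.
\end{proof}

The same interpolation in $\tau$ extends (\ref{eqn:GPS}) to all weights of the form $(2x,-x,2y,-y,-x-y)$.

\begin{example}
The coefficient of $p_1^2$ in the logarithm of the right side of (\ref{eqn:Spin}) is
$$\frac{A_2}{[1][2]}-\frac{A_1^2}{2[1]^2}
=\frac{2\tau-1}8\Big(1+\frac{(\tau-1)(10\tau-1)}{24\tau}\epsilon^2+\cdots\Big).$$
This agrees with a direct computation on $\Mbar_{1,2}$.
\end{example}

\subsection{Hurwitz numbers}

In (\ref{eqn:Spin}) replace $p_d$ by $\epsilon^dp_d$, and let $\tau\to\infty$ with $z=\tau\epsilon^2$ fixed.
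Then $A_k\to e^{zk^3/12}$, and $\tau^{-3g}$ times the Hodge class tends to $(-2)^g\La(1)\La(-\frac12)$.
The limit is the known ELSV formula for spin Hurwitz numbers with completed $3$-cycles \cite{GKL,AS,GKLS}.
So Theorem \ref{thm:Spin} deforms that formula in the way the Mari\~no--Vafa formula deforms the ordinary ELSV formula.

For ordinary Hurwitz numbers, Zhou conjectured at the end of \cite{Zh} that the series below is a polynomial
in $\cS(\lambda),\cS(2\lambda),\dots$.
This is independent of the preceding results.
It follows from a divisibility property that is also noted in \cite{DLM}.

\begin{proposition}
For $\mu\neq(1)$, the series
$$\sum_{g\geq0}\lambda^{2g}\int_{\Mbar_{g,l(\mu)}}\frac{\La(1)}{\prod_i(1-\mu_i\psi_i)}$$
is $\cS(\lambda)^{|\mu|+l(\mu)-3}$ times a finite rational linear combination of the $\cS(k\lambda)$.
For $\mu=(1)$ it equals $1$.
\end{proposition}

\begin{proof}
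Put $m=|\mu|+l(\mu)-2$.
By the ELSV formula and \cite[Theorem 4.1]{Zh}, $\lambda^m$ times the series is a Laurent polynomial in $e^\lambda$,
equal to $1$ when $\mu=(1)$.
It has parity $(-1)^m$ and vanishes to order $m$ at $\lambda=0$.
For $m\geq1$, its quotient by $(2\sinh(\lambda/2))^{m-1}$ is therefore a Laurent polynomial in $e^{\lambda/2}$
that is odd in $\lambda$.
Such a function is a linear combination of the $\sinh(k\lambda/2)$.
\end{proof}

\end{document}
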